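\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{geometry,enumerate,amssymb,amsthm,amsmath,booktabs}
\usepackage[colorlinks,breaklinks]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}

\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Aa}{\mathbf{a}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[The fractal Weyl law for open baker's maps]{The fractal Weyl law for almost every quantization of the open baker's map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the fractal Weyl law, as an asymptotic formula, for open quantum baker's maps perturbed by random matrices of norm $O(N^{-\infty})$. Almost surely, the number of eigenvalues outside a disk is $(c+o(1))N^\delta$, where $\delta$ is the dimension of the underlying Cantor set and $c$ is a deterministic function of the radius. We give an explicit lower bound for $c$, which is positive at small radii for every admissible alphabet in a prime base. The unperturbed map obeys the same formula whenever its resolvent is polynomially bounded on the boundary of the disk.
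\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a non-elementary convex cocompact hyperbolic surface of infinite area, with limit set of dimension $\delta$. Write $M_X(\sigma,T)$ for the number of its resonances $s$ with $\mathrm{Re}(s)\ge\sigma$ and $|\mathrm{Im}(s)-T|\le1$. Guillop\'e--Lin--Zworski \cite{GLZ} showed that $M_X(\sigma,T)=O(T^\delta)$. For $\sigma>\delta/2$ the exponent has since been lowered by Naud \cite{Naud14}, Dyatlov \cite{Dya19}, Cunningham \cite{Cun26} and Soares \cite{Soa26}.

All of these are upper bounds. The \emph{fractal Weyl law}, conjectured by Lu--Sridhar--Zworski \cite{LSZ} after work of Sj\"ostrand \cite{Sjo90}, asserts that $T^\delta$ is the true order of growth in a wide enough strip. The lower bounds that come from the trace formula \cite{GZ99,JN12} are far smaller.

We study this conjecture in its standard model, the open quantum baker's map, in the form given by Dyatlov--Jin \cite{DJ17}. Fix a base $M\ge4$ and an alphabet $\A\subset\{1,\dots,M-2\}$ with $|\A|\ge2$. From now on,
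\[
\CC:=\Big\{\sum_{j\ge1}a_jM^{-j}:a_j\in\A\Big\}\subset(0,1),\qquad \delta:=\log_M|\A|\in(0,1).
\]
Fix $\chi\in C_c^\infty((0,1);[0,1])$ equal to $1$ near $\CC$. Let $\mathcal F_N$ be the unitary matrix $(N^{-1/2}e^{-2\pi ixy/N})_{0\le x,y<N}$ and let $\chi_N:=\diag(\chi(x/N))$. For $N=M^k$, the \emph{open quantum baker's map} is
\[
B_N:=\mathcal F_N^*\,\diag\big(\chi_{N/M}\mathcal F_{N/M}\chi_{N/M},\dots,\chi_{N/M}\mathcal F_{N/M}\chi_{N/M}\big)\,I_\A,
\]
where $I_\A$ is the projection onto the indices $y$ with $\lfloor My/N\rfloor\in\A$. For a matrix $B$, put
\[
\NN(B,\nu):=\#\{\lambda\in\operatorname{Sp}(B):|\lambda|\ge M^{-\nu}\},
\]
with algebraic multiplicities. In the analogy with surfaces, $N$ corresponds to $T$ and $\nu$ to $\frac12-\sigma$. The line $\sigma=\delta/2$ in the Jakobson--Naud conjecture \cite{JN12} becomes $\nu=\frac{1-\delta}2$.

Dyatlov--Jin \cite{DJ17} proved that $\NN(B_N,\nu)=O(N^{\delta+\epsilon})$, with a smaller exponent for $\nu<\frac{1-\delta}2$. Cunningham \cite{Cun26} improved that smaller exponent, and Li \cite{Li22} obtained the bound $O(N^\delta)$. Nonnenmacher--Zworski \cite{NZ07} proved an asymptotic formula for the Walsh model. There $\mathcal F_N$ is replaced by a tensor power of $\mathcal F_M$, so that the spectrum can be written down. To our knowledge, no lower bound of order $N^\delta$ is in the literature for $B_N$, or for any operator that differs from it by $O(N^{-\infty})$.

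Let $F_\A$ be the $\A\times\A$ submatrix of $\mathcal F_M$, and define $\nu_0$ by
\[
|\det F_\A|=M^{-\nu_0|\A|}.
\]
Hadamard's inequality gives $\frac{1-\delta}2\le\nu_0\le\infty$. The number $\nu_0$ is finite for every alphabet when $M$ is prime, by Chebotar\"ev's theorem (see \cite{Tao05}). It is also finite in every base when $\A$ is an interval, since $\det F_\A$ is then a Vandermonde determinant. Let $G_N$ denote an $N\times N$ matrix of independent standard complex Gaussians.

\begin{theorem}[Main Theorem]\label{thm:main}
There exist a non-decreasing function $c\colon[0,\infty)\to[0,\infty)$ and a constant $K_0$, both depending only on $M,\A,\chi$, with the following properties.
\begin{enumerate}[(i)]
\item If $c$ is continuous at $\nu$ and $K\ge2\nu+K_0$, then almost surely
\begin{equation}\label{eq:main}
\NN(B_N+N^{-K}G_N,\nu)=(c(\nu)+o(1))\,N^\delta,\qquad k\to\infty.
\end{equation}
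\item There is a sequence $K_k\to\infty$ such that, almost surely, \eqref{eq:main} holds with $K=K_k$ at all continuity points $\nu$ of $c$.
\item We have $c(\nu)=0$ for $\nu<\frac{1-\delta}2$, and
\[
c(\nu)\ge\frac{\nu-\nu_0}{\nu-\frac{1-\delta}2}\qquad\text{for }\nu>\nu_0.
\]
\end{enumerate}
\end{theorem}

The perturbation in (ii) is $O(N^{-\infty})$, so it changes no term of any semiclassical expansion. In this sense almost every quantization of the open baker's map obeys the fractal Weyl law. Table~\ref{tab:comparison} compares the theorem with earlier results.

Part (iii) is strongest when $F_\A$ is a multiple of a unitary matrix, as it is for $M=6$ and $\A=\{1,4\}$. In that case $\nu_0=\frac{1-\delta}2$, and at least $(1-o(1))N^\delta$ eigenvalues of the perturbed map accumulate on the Jakobson--Naud circle $|\lambda|=M^{-(1-\delta)/2}$. Dyatlov--Jin \cite{DJ17} observed such a band numerically for these alphabets.

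\begin{table}[htbp]
\centering
\caption{Results on the number of eigenvalues with $|\lambda|\ge M^{-\nu}$, for large $\nu$.}
\label{tab:comparison}
\begin{tabular}{l|l|l}
\toprule
Source & Operator & Count\\
\midrule
Nonnenmacher--Zworski \cite{NZ07} & Walsh model & asymptotic formula\\
Dyatlov--Jin \cite{DJ17} & $B_N$ & $O(N^{\delta+\epsilon})$\\
Li \cite{Li22} & $B_N$ & $O(N^\delta)$\\
Theorem~\ref{thm:main} & $B_N+O(N^{-\infty})$, almost surely & $(c(\nu)+o(1))N^\delta$\\
\bottomrule
\end{tabular}
\end{table}

Randomness enters only through a crude resolvent bound. The underlying statement is deterministic, and it applies to $B_N$ itself.

\begin{theorem}\label{thm:det}
Let $\nu\ge0$, and let $\widetilde B_N$ be matrices with $\|\widetilde B_N-B_N\|\le N^{2-2\nu-K_0}$.
\begin{enumerate}[(i)]
\item We have
\[
\limsup_{k\to\infty}N^{-\delta}\int_{-\infty}^\nu\NN(\widetilde B_N,\nu')\,d\nu'\le\int_0^\nu c(\nu')\,d\nu'.
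\]
\item Assume that $c$ is continuous at $\nu$. Assume also that, for some fixed $K$ and all large $k$, the bound $\|(\widetilde B_N-z)^{-1}\|\le N^K$ holds at the vertices $z$ of a regular $\lfloor k/6\rfloor$-gon inscribed in the circle $|z|=M^{-\nu}$. Then
\[
\NN(\widetilde B_N,\nu)=(c(\nu)+o(1))N^\delta.
\]
\end{enumerate}
\end{theorem}

Thus the unperturbed map can violate the asymptotic formula only if its resolvent grows faster than every power of $N$ along a subsequence. We do not exclude this possibility. We also do not prove that $c\not\equiv0$ when $\det F_\A=0$, and we do not prove the fractal Weyl law for hyperbolic surfaces.

Random perturbations were used to stabilize non-normal spectra by \'Sniady \cite{Sni02} and Hager--Sj\"ostrand \cite{HS08}, and for resonances by Sj\"ostrand \cite{Sjo14}. The counts in those works have the order of the ordinary Weyl law. Here they are smaller by a power of $N$. Moreover, a perturbation of size $N^{-K}$ with $K$ large is felt only after many Ehrenfest times $k=\log_MN$, whereas $B_N^n$ can be described explicitly only for $n\le k$.

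The paper is organized as follows. Section~\ref{sec:prelim} contains facts about singular values, a formula for the powers of $B_N$, and a determinant identity. Section~\ref{sec:proof} contains the proof, which has three parts.

First, we work in a space weighted by the distance to the Cantor set, as Li \cite{Li22} does. For $n\le k/3$, the power $B_N^n$ is then close to a direct sum of copies of one matrix that does not depend on $k$. Subadditivity shows that its singular values have limiting exponential rates. This parallels the description of the Brown measure by Haagerup--Schultz \cite{HS09}.

Second, an exact determinant shows that at least $(1-o(1))N^\delta$ of these rates are finite when $\nu_0<\infty$.

Third, the rates at times $n$ and $2n$ agree. This forces the expanding directions of two consecutive blocks to be transversal, apart from $o(N^\delta)$ exceptions, and the resolvent bound makes the exceptions harmless. The comparison of $n$ with $2n$ is in the spirit of the avalanche principle of Goldstein--Schlag \cite{GS01}, but it needs no gap between singular values.

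\subsection{Notation}
All logarithms below are to base $M$, and $\log^+:=\max(\log,0)$. We put $e(x):=e^{2\pi ix}$. For $f\in\ell^2(\Z)$ and $\varphi\in C_c^\infty(\R)$, we put $\hat f(\xi):=\sum_yf(y)e(-y\xi)$ and $\check\varphi(t):=\int\varphi(\xi)e(t\xi)\,d\xi$. Matrices indexed by $\{0,\dots,N-1\}$ are extended by zero to $\ell^2(\Z)$. Constants may depend on $M,\A,\chi$, and in Section~\ref{sec:proof} also on the parameters $P$ and $\nu$. They never depend on $k$, $l$ or $n$. Note that $N^\delta=|\A|^k$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Singular values}
For a bounded operator $T$ between Hilbert spaces, let $s_1(T)\ge s_2(T)\ge\dots$ be its singular values (approximation numbers), and set
\[
\Phi(T):=\sum_j\log^+s_j(T)=\sup_{j\ge0}\log\|{\textstyle\bigwedge^j}T\|.
\]

\begin{lemma}\label{lem:Phi}
\begin{enumerate}[(i)]
\item We have $\Phi(ST)\le\Phi(S)+\Phi(T)$ and $\Phi(S\oplus T)=\Phi(S)+\Phi(T)$.
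\item If $T$ is a matrix with eigenvalues $\lambda_j$, then $\sum_j\log^+|\lambda_j|\le\Phi(T)$.
\item If $\|S-T\|\le\frac12$, then $\Phi(S)\le\Phi(2T)$ and
\[
|\Phi(S)-\Phi(T)|\le\#\{j:s_j(T)\ge\tfrac12\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the two expressions for $\Phi$. Part (ii) is Weyl's inequality; see \cite[Chapter~1]{Simon}. Part (iii) follows from $|s_j(S)-s_j(T)|\le\|S-T\|$.
\end{proof}

\subsection{The kernel of the baker's map}
For $a\in\A$, let $\phi_a(\xi):=(a+\xi)/M$, and let $S_a$ be the operator on $\ell^2(\Z)$ with kernel
\[
S_a(x,y):=M^{-1/2}e(ax/M)\,\check\chi(x/M-y).
\]
Write $\tau_bf:=f(\cdot+b)$ for $b\in\Z$, so that $\tau_{Mb}S_a=S_a\tau_b$. Define
\[
B^\circ:=\sum_{a\in\A}S_a\,\chi(M\cdot/N)\,\tau_{aN/M}.
\]

\begin{lemma}\label{lem:kernel}
We have $\|B_N-B^\circ\|=O(N^{-\infty})$.
\end{lemma}

\begin{proof}
Put $N':=N/M$. Let $0\le x<N$ and $y=aN'+y'$, with $a\in\A$ and $0\le y'<N'$. By the definition of $B_N$ and Poisson summation,
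\begin{align*}
B_N(x,y)&=\frac{e(ax/M)}{\sqrt M\,N'}\,\chi(y'/N')\sum_{m}\chi(m/N')\,e\Big(\frac{m(x/M-y')}{N'}\Big)\\
&=M^{-1/2}e(ax/M)\,\chi(y'/N')\sum_{j\in\Z}\check\chi(x/M-y'+jN').
\end{align*}
The term $j=0$ is $B^\circ(x,y)$. On the support of $\chi$, the point $y'/N'$ stays away from $0$ and $1$. Since $\check\chi$ is a Schwartz function, the terms with $j\ne0$ contribute $O(N^{-\infty})$. So do the rows of $B^\circ$ with $x\notin[0,N)$.
\end{proof}

For $\Aa=a_1\cdots a_n\in\A^n$ with $n\le k$, put $b_j:=N\,\phi_{a_j}\circ\dots\circ\phi_{a_1}(0)$, which is a multiple of $N/M^j$. Moving all translations to the right, we find
\begin{equation}\label{eq:power}
(B^\circ)^n=\sum_{\Aa\in\A^n}S_{a_1}\chi^{(1)}S_{a_2}\chi^{(2)}\cdots S_{a_n}\chi^{(n)}\tau_{b_n},
\end{equation}
where $\chi^{(j)}$ is multiplication by
\[
\chi^{(j)}(t):=\chi\big(\phi_{a_{j-1}}\circ\dots\circ\phi_{a_1}(M^jt/N)\big).
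\]

Without the cutoffs $\chi^{(j)}$, the products can be computed exactly. Let
\[
\CC_n:=\Big\{\sum_{j=1}^na_jM^{n-j}:a_j\in\A\Big\}\subset\Z,\qquad\text{so that}\qquad M^n\CC=\CC_n+\CC.
\]

\begin{lemma}\label{lem:Sa}
Let $S_\Aa:=S_{a_1}\cdots S_{a_n}$ and $\xi_\Aa:=\sum_ja_jM^{n-j}$. Then
\begin{equation}\label{eq:Sa}
S_\Aa f(x)=M^{-n/2}e(x\xi_\Aa/M^n)\int_0^1\chi_\Aa(\xi)\hat f(\xi)\,e(x\xi/M^n)\,d\xi,
\end{equation}
where $\chi_\Aa:=\chi\cdot(\chi\circ\phi_{a_n})\cdots(\chi\circ\phi_{a_2}\circ\dots\circ\phi_{a_n})$. For every $q$, uniformly in $n$ and $\Aa$,
\begin{equation}\label{eq:Sabound}
|S_\Aa(x,y)|\le C_qM^{-n/2}(1+|x/M^n-y|)^{-q}.
\end{equation}
\end{lemma}

\begin{proof}
The function $\widehat{S_af}$ vanishes outside $\phi_a([0,1])$ modulo $1$, and $\widehat{S_af}(\phi_a(\xi))=M^{1/2}\chi(\xi)\hat f(\xi)$ for $\xi\in[0,1]$. Iterating gives \eqref{eq:Sa}. The $j$-th factor of $\chi_\Aa$ takes values in $[0,1]$, and its derivatives are $O(M^{-j})$. Hence every derivative of $\chi_\Aa$ is bounded uniformly in $\Aa$, and \eqref{eq:Sabound} follows by integration by parts.
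\end{proof}

\subsection{A determinant}
The next identity comes from the factorization behind the fast Fourier transform, which was applied to discrete Cantor sets in \cite{DJ17}.

\begin{lemma}\label{lem:FFT}
The matrix $F_n:=\big(M^{-n/2}e(x\xi/M^n)\big)_{x,\xi\in\CC_n}$ satisfies $|\det F_n|=M^{-\nu_0n|\A|^n}$.
\end{lemma}

\begin{proof}
Write $x=b+Mx'$ and $\xi=M^{n-1}a+\xi'$, with $a,b\in\A$ and $x',\xi'\in\CC_{n-1}$. Then
\[
e(x\xi/M^n)=e(x'\xi'/M^{n-1})\,e(b\xi'/M^n)\,e(ba/M).
\]
So $F_n$ is the product of $1\otimes F_{n-1}$, a diagonal unitary matrix, and $F_1\otimes1$. Therefore $|\det F_n|=|\det F_{n-1}|^{|\A|}\,|\det F_1|^{|\A|^{n-1}}$. Since $F_1$ is the complex conjugate of $F_\A$, the claim follows by induction.
\end{proof}

\subsection{Gaussian matrices}
We need only a weak form of the estimate of Sankar--Spielman--Teng \cite{SST}.

\begin{lemma}\label{lem:gauss}
Let $T$ be a fixed $N\times N$ matrix and $\eta>0$. Each of the events $\|G_N\|>N^2$ and $\|(T+\eta G_N)^{-1}\|>N^2/\eta$ has probability at most $N^{-2}$.
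\end{lemma}

\begin{proof}
The first bound follows from $\mathbb E\|G_N\|_{\mathrm{HS}}^2=N^2$. For the second, let $d_j$ be the distance from the $j$-th column of $T+\eta G_N$ to the span of the other columns. Then $\|(T+\eta G_N)^{-1}\|^2\le\sum_jd_j^{-2}$. Conditionally on the other columns, $d_j$ is at least the modulus of a complex Gaussian of variance $\eta^2$. Hence $\mathbb P(d_j<\eta N^{-3/2})\le N^{-3}$, and we sum over $j$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Fix $C_1\ge1$ and $\kappa>0$ such that
\[
\sup_{\theta\in\R}\sum_{t\in\Z}|\check\chi(\theta+t)|\le C_1,\qquad|\A|\,C_1\le M^\kappa.
\]
Given a parameter $P\ge20$, put $p:=P+\kappa+1$. For $l\ge0$, define
\[
d_l(x):=\dist(x,M^l\CC),\qquad w_l(x):=(1+d_l(x))^{-p}.
\]
Throughout this section, $\widetilde B$ is any $N\times N$ matrix with
\begin{equation}\label{eq:close}
\|\widetilde B-B_N\|\le N^{-2p-1},
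\end{equation}
and $Q:=w_k\widetilde Bw_k^{-1}$. The proof rests on two propositions. The first describes the singular values of $Q^n$.

\begin{prop}\label{prop:sing}
There exist $n_0$ and a convex non-decreasing function $u_P$ on $(-\infty,P-2]$ such that the following holds for $n_0\le n\le k/3$.
\begin{enumerate}[(i)]
\item We have $\|Q^n\|\le M^{Cn}$, and at most $CN^\delta$ singular values of $Q^n$ exceed $M^{-(P-1)n}$.
\item For each $\nu\le P-2$, we have $\Phi(M^{\nu n}Q^n)=(u_P(\nu)+o(1))\,nN^\delta$ as $n\to\infty$, uniformly in $k$ and $\widetilde B$.
\item We have $u_P(\nu)=0$ for $\nu\le\frac{1-\delta}2$, and $u_P(\nu)\ge\nu-\nu_0$ for all $\nu\le P-2$.
\end{enumerate}
\end{prop}

The second is a statement of linear algebra that passes from singular values to eigenvalues.

\begin{prop}\label{prop:linalg}
Let $R$ be an $N\times N$ matrix with at most $D$ singular values larger than $1/N$, where $D\ge1$. Let $n,L\ge1$ and $\epsilon>0$ satisfy $100\le M^{\epsilon n}<N$, and assume that
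\[
\|R\|\le M^{Ln},\qquad\|(1-R)^{-1}\|\le M^{Ln}.
\]
Let $m$ be the number of singular values of $R$ in $[M^{-\epsilon n},M^{\epsilon n}]$, and let $\Delta:=2\Phi(R)-\Phi(R^2)$. Then, with an absolute constant $C$,
\[
\log|\det(1-R)|\ge\Phi(R)-C(\epsilon n+1)D-18L\Big(nm+\frac{\Delta+D}\epsilon\Big).
\]
\end{prop}

We first derive the theorems from these propositions.

\medskip
\noindent\textbf{Deduction of Theorems~\ref{thm:main} and~\ref{thm:det}.}
Put $n:=\lfloor k/6\rfloor$, and let
\[
J(\nu):=\sum_{\lambda\in\operatorname{Sp}(\widetilde B)}\log^+(M^\nu|\lambda|)=\int_{-\infty}^\nu\NN(\widetilde B,\nu')\,d\nu'.
\]

\emph{Step 1: the upper bound.} The matrices $Q$ and $\widetilde B$ have the same eigenvalues. Lemma~\ref{lem:Phi}(ii) and Proposition~\ref{prop:sing}(ii) therefore give
\begin{equation}\label{eq:upper}
J(\nu)\le n^{-1}\Phi(M^{\nu n}Q^n)=(u_P(\nu)+o(1))N^\delta,\qquad\nu\le P-2.
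\end{equation}

\emph{Step 2: the lower bound.} Let $0\le\nu\le P-20$ be a point at which $u_P$ is differentiable. Assume that, for some $z$ with $|z|=M^{-\nu}$,
\begin{equation}\label{eq:res}
\|(\widetilde B-\omega z)^{-1}\|\le N^K\qquad\text{whenever }\omega^n=1.
\end{equation}
We apply Proposition~\ref{prop:linalg} to $R:=(Q/z)^n$. By Proposition~\ref{prop:sing}(i), for large $k$ all but $D=CN^\delta$ singular values of $R$ are at most $M^{-19n}\le N^{-2}$. We also have
\[
(1-R)^{-1}=\frac1n\sum_{\omega^n=1}w_k\big(1-\widetilde B/(\omega z)\big)^{-1}w_k^{-1},
\]
and $(1+N)^{-p}\le w_k\le1$ on $[0,N)$. So the norm hypotheses hold with some $L$ independent of $k$. Since $2n\le k/3$, Proposition~\ref{prop:sing}(ii) applies at both times $n$ and $2n$, and gives
\[
\Delta=o(nN^\delta).
\]

Now fix $0<\epsilon<1$. Each singular value of $R$ contributes a non-negative amount to
\[
\Phi(M^{2\epsilon n}R)+\Phi(M^{-2\epsilon n}R)-2\Phi(R),
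\]
and each one in $[M^{-\epsilon n},M^{\epsilon n}]$ contributes at least $\epsilon n$. Hence $m\le(\vartheta(\epsilon)+o(1))N^\delta$, where
\[
\vartheta(\epsilon):=\frac{u_P(\nu+2\epsilon)+u_P(\nu-2\epsilon)-2u_P(\nu)}\epsilon.
\]
Proposition~\ref{prop:linalg} now yields
\[
\log|\det(1-R)|\ge\big(u_P(\nu)-C\epsilon-18L\vartheta(\epsilon)-o(1)\big)\,nN^\delta.
\]

On the other hand, by Lemma~\ref{lem:Phi}(ii), the number of eigenvalues $\mu$ of $R$ with $|\mu|\ge1/N$ is at most $\Phi(N^2R)/k=O(N^\delta)$. It follows that
\[
\log|\det(1-R)|\le\sum_\mu\log(1+|\mu|)\le nJ(\nu)+O(N^\delta).
\]
By differentiability, $\vartheta(\epsilon)\to0$ as $\epsilon\to0$. Together with \eqref{eq:upper}, we obtain
\begin{equation}\label{eq:equal}
J(\nu)=(u_P(\nu)+o(1))N^\delta.
\end{equation}

\emph{Step 3: counting.} For $0<h<1$ we have
\[
\frac{J(\nu)-J(\nu-h)}h\le\NN(\widetilde B,\nu)\le\frac{J(\nu+h)-J(\nu)}h.
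\]
Insert \eqref{eq:equal} at $\nu$ and \eqref{eq:upper} at $\nu\pm h$. Letting $k\to\infty$ and then $h\to0$, we get
\begin{equation}\label{eq:count}
\NN(\widetilde B,\nu)=(u_P'(\nu)+o(1))N^\delta.
\end{equation}
For fixed $P,\nu,K$, the error term is uniform over all $\widetilde B$ that satisfy \eqref{eq:close} and \eqref{eq:res}.

\emph{Step 4: random perturbations.} Let $\widetilde B=B_N+N^{-K}G_N$ with $K\ge2p+3$. By Lemma~\ref{lem:gauss}, outside an event of probability at most $(n+1)N^{-2}$, both \eqref{eq:close} and \eqref{eq:res} hold, the latter with $z=M^{-\nu}$ and exponent $K+2$. By the Borel--Cantelli lemma, \eqref{eq:equal} and \eqref{eq:count} hold almost surely.

The left side of \eqref{eq:equal} does not involve $P$. Taking $K$ large enough for two values $P$ and $P'$, we see that $u_P=u_{P'}$ at their common points of differentiability in $[0,\min(P,P')-20]$. By continuity, they agree on this whole interval. These restrictions therefore define one convex function $u$ on $[0,\infty)$. Let $c$ be its right derivative.

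Given $\nu\ge0$, choose $P=\nu+21$, and put $K_0:=2\kappa+47$. Then $2p+3=2\nu+K_0$. Theorem~\ref{thm:det} follows from \eqref{eq:upper} and \eqref{eq:count}, and Theorem~\ref{thm:main}(i) follows from the first paragraph of this step. Theorem~\ref{thm:main}(iii) follows from Proposition~\ref{prop:sing}(iii), since convexity gives $c(\nu)\ge u(\nu)/(\nu-\frac{1-\delta}2)$ for $\nu>\frac{1-\delta}2$.

\emph{Step 5: perturbations of size $O(N^{-\infty})$.} Choose a sequence $(\nu_i)_{i\ge1}$ of continuity points of $c$ that is dense in $[0,\infty)$. For an integer $K$, let $I_K$ be the set of $i\le K$ with $2\nu_i+K_0\le K$. By the uniformity in Step~3, there is a number $k(K)$ such that, for $k\ge k(K)$,
\[
\big|N^{-\delta}\NN(B_N+N^{-K}G_N,\nu_i)-c(\nu_i)\big|\le1/K\qquad\text{for all }i\in I_K,
\]
outside an event of probability at most $K(n+1)N^{-2}$. Let $K_k\to\infty$ so slowly that $K_k\le k$ and $k(K_k)\le k$ for large $k$. The Borel--Cantelli lemma gives \eqref{eq:main} at every $\nu_i$, almost surely. Monotonicity in $\nu$ extends it to all continuity points. This proves Theorem~\ref{thm:main}(ii). \qed

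\medskip
It remains to prove the two propositions.

\subsection{Decomposition into identical blocks}
For $l\ge n$, consider the model operator
\[
Y_{n,l}\colon\bigoplus_{\Aa\in\A^n}\ell^2(\Z)\to\ell^2(\Z),\qquad Y_{n,l}(f_\Aa):=\sum_{\Aa\in\A^n}w_lS_\Aa w_{l-n}^{-1}f_\Aa.
\]
Directly from the definition,
\begin{equation}\label{eq:compose}
Y_{n+n',l}=Y_{n,l}\circ Y_{n',l-n}^{\oplus|\A|^n},\qquad l\ge n+n'.
\end{equation}
The kernel of $S_\Aa$ is a sum, over paths $t_0,t_1,\dots,t_n\in\Z$, of the products $\prod_jS_{a_j}(t_{j-1},t_j)$. To such a path we attach the quantities
\[
\theta_j:=t_{j-1}/M-t_j,\qquad\Pi:=\prod_{j=1}^n\big(1+M^{j-n}|\theta_j|\big).
\]
Since $t_0-M^jt_j=\sum_{i\le j}M^i\theta_i$, we have
\begin{equation}\label{eq:drift}
|t_0-M^jt_j|\le M^n(\Pi-1),\qquad0\le j\le n.
\end{equation}
Call the path \emph{short} if $d_l(t_0)\le M^n$ and $\Pi\le M^n$. Let $Z_{n,l}$ be the operator obtained from $Y_{n,l}$ by keeping only the short paths. It has finite rank. We call two operators \emph{equivalent} if they have the same non-zero singular values, with multiplicities.

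\begin{lemma}\label{lem:blocks}
There exists $n_0$ such that the following holds for all $n\ge n_0$.
\begin{enumerate}[(i)]
\item For $l\ge n$, we have $\|Y_{n,l}\|\le M^{Cn}$ and $\|Y_{n,l}-Z_{n,l}\|\le M^{-Pn}$.
\item For $l\ge3n$, the operator $Z_{n,l}$ is equivalent to the direct sum of $|\A|^{l-3n}$ copies of $Z_{n,3n}$.
\item For $k\ge3n$, the operator $Q^n$ is within distance $M^{-Pn}$ of an operator equivalent to $Z_{n,k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $0<\eta\le1$ and $s\ge0$, convexity gives $(1+\eta s)^{2p}\le1+\eta(1+s)^{2p}$. By Schur's test, the kernel
\[
|S_{a_j}(t_{j-1},t_j)|\,\big(1+M^{j-n}|\theta_j|\big)^{2p}
\]
therefore defines an operator of norm at most $C_1+C_pM^{j-n}$. The product of these norms over $1\le j\le n$ is $O(C_1^n)$. Consequently, if we replace each path product by its modulus times $\Pi^{2p}$ and sum over $\Aa$, we get an operator of norm $O(M^{\kappa n})$.

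By \eqref{eq:drift}, we have $d_{l-n}(t_n)\le M^{-n}d_l(t_0)+\Pi-1$. Hence
\begin{equation}\label{eq:ratio}
\frac{w_l(t_0)}{w_{l-n}(t_n)}\le\Big(\frac{1+M^{-n}d_l(t_0)}{1+d_l(t_0)}\Big)^p\,\Pi^p.
\end{equation}
The right side is always at most $\Pi^{2p}$, which gives the bound on $\|Y_{n,l}\|$. If the path is not short, the right side is at most $2^pM^{-pn}\Pi^{2p}$. So the paths that are not short contribute an operator of norm
\begin{equation}\label{eq:long}
O(M^{(\kappa-p)n})=O(M^{-(P+1)n}),
\end{equation}
which is at most $\frac12M^{-Pn}$ for $n\ge n_0$.

(ii) We have
\[
M^l\CC=\bigsqcup_{\gamma\in\CC_{l-3n}}M^{3n}(\gamma+\CC),\qquad M^{l-n}\CC=\bigsqcup_{\gamma\in\CC_{l-3n}}M^{2n}(\gamma+\CC).
\]
A short path starts within distance $M^n$ of one of the sets $M^{3n}(\gamma+\CC)$. By \eqref{eq:drift}, it ends within distance $M^n$ of $M^{2n}(\gamma+\CC)$, for the same $\gamma$. Since $\CC$ is a compact subset of $(0,1)$, its distinct integer translates are uniformly separated. For $n\ge n_0$, the neighborhoods belonging to different $\gamma$ are therefore disjoint, and on each of them $d_l$ and $d_{l-n}$ are the distances to the corresponding piece. Thus $Z_{n,l}$ is block diagonal, with one block for each $\gamma$.

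The shift $t_j\mapsto t_j+M^{3n-j}\gamma$ preserves the numbers $\theta_j$ and the phases $e(a_jt_{j-1}/M)$. It therefore identifies $Z_{n,3n}$ with the block of index $\gamma$.

(iii) By \eqref{eq:close} and Lemma~\ref{lem:kernel}, and since $\|B_N\|\le1$, we have $\|\widetilde B^n-(B^\circ)^n\|=O(nN^{-2p-1})$. Both operators vanish on functions supported outside $[0,N)$. Hence
\[
\|Q^n-w_k(B^\circ)^nw_k^{-1}\|=O(nN^{-p-1}),
\]
which is at most $\frac12M^{-Pn}$ once $n_0$ is large.

Expand \eqref{eq:power} as a sum over paths. Since $b_n+M^{k-n}\CC\subset M^k\CC$, we have $w_k(t_n+b_n)\ge w_{k-n}(t_n)$. Also $0\le\chi^{(j)}\le1$. So \eqref{eq:ratio} and \eqref{eq:long}, with $l=k$, apply again to the paths that are not short.

On a short path, \eqref{eq:drift} shows that $M^jt_j/N$ lies within $M^{2n}/N\le M^{-n}$ of $\CC$. The maps $\phi_a$ are contractions that send $\CC$ into itself. Hence $\chi^{(j)}(t_j)=1$ for all $j$ when $n\ge n_0$.

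Finally, the endpoint of a short path satisfies $d_{k-n}(t_n)\le M^n$, and $k-n\ge2n$. By the separation used in (ii), the map $(\Aa,t_n)\mapsto t_n+b_n$ is injective on such endpoints, and $w_k(t_n+b_n)=w_{k-n}(t_n)$. So the short paths give exactly $Z_{n,k}$, with its columns relabeled.
\end{proof}

\subsection{The limiting rates}
We now prove Proposition~\ref{prop:sing}.

\begin{proof}[Proof of parts (i) and (ii)]
The bound on $\|Q^n\|$ follows from Lemma~\ref{lem:blocks}. For $n_0\le n\le2n_0$, the same lemma shows that $Q^n$ is within distance $M^{-Pn}$ of an operator of rank $O(N^\delta)$. Thus $\Phi(M^{Pn}Q^n)=O(N^\delta)$ for these $n$. Every $n\ge n_0$ is a sum of integers in $[n_0,2n_0]$, so Lemma~\ref{lem:Phi}(i) gives
\begin{equation}\label{eq:apriori}
\Phi(M^{Pn}Q^n)\le CnN^\delta,\qquad n_0\le n\le k/3.
\end{equation}
Each singular value of $Q^n$ above $M^{-(P-1)n}$ contributes at least $n$ to the left side. This proves (i).

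Apply (i) with $k=l$ and $\widetilde B=B_{M^l}$. By Lemma~\ref{lem:blocks}, for $l\ge3n$ at most $C|\A|^l$ singular values of $Z_{n,l}$ exceed $2M^{-(P-1)n}$. For $\nu\le P-2$, define
\[
\varphi_n(\nu):=|\A|^{-3n}\,\Phi(M^{\nu n}Z_{n,3n}).
\]
Lemmas~\ref{lem:Phi}(iii) and~\ref{lem:blocks} now give, for $n\ge n_0$ and $k,l\ge3n$,
\begin{equation}\label{eq:compare}
\begin{aligned}
\Phi(M^{\nu n}Q^n)&=|\A|^k\,(\varphi_n(\nu)+O(1)),\\
\Phi(M^{\nu n}Y_{n,l})&=|\A|^l\,(\varphi_n(\nu)+O(1)).
\end{aligned}
\end{equation}
Take $k\ge3(n+n')$ and write $Q^{n+n'}=Q^nQ^{n'}$. By \eqref{eq:compare} and Lemma~\ref{lem:Phi}(i),
\[
\varphi_{n+n'}(\nu)\le\varphi_n(\nu)+\varphi_{n'}(\nu)+C,\qquad n,n'\ge n_0.
\]
By Fekete's lemma, the limit
\[
u_P(\nu):=\lim_{n\to\infty}\varphi_n(\nu)/n
\]
exists and is finite. It is convex and non-decreasing, because each $\varphi_n$ is. Part (ii) follows from \eqref{eq:compare}.
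\end{proof}

\begin{proof}[Proof of part (iii)]
Let $Y'$ be the restriction of $Y_{n,l}$ to the rows $x$ with $d_l(x)\le M^n$. All non-zero rows of $Z_{n,l}$ are of this kind, so $\|Y_{n,l}-Y'\|\le M^{-Pn}$. On these rows, $w_{l-n}(y)^{-1}\le(2+|x/M^n-y|)^p$. The set $M^l\CC$ is covered by $|\A|^l$ unit intervals, so $\sum_xw_l(x)^2\le C|\A|^l$. Hence \eqref{eq:Sabound} gives
\[
\|Y'\|_{\mathrm{HS}}^2\le C|\A|^nM^{-n}\sum_xw_l(x)^2\le CM^{(\delta-1)n}|\A|^l.
\]
Since $\Phi(T)\le\|T\|_{\mathrm{HS}}^2$, Lemma~\ref{lem:Phi}(iii) and \eqref{eq:compare} show that $\varphi_n(\nu)=O(1)$ for $\nu\le\frac{1-\delta}2$. So $u_P(\nu)=0$ in that range.

For the lower bound we may assume $\nu_0<\infty$. Let $\mathcal U\subset(0,1)$ be a small metric neighborhood of $\CC$ on which $\chi=1$. Each $\phi_a$ maps $\mathcal U$ into itself, so $\chi_\Aa=1$ on $\mathcal U$ for every $\Aa$. Choose a non-zero function $\psi\in C_c^\infty(\mathcal U)$ with $\psi\ge0$, supported in an interval of length at most $\frac14$. Put $g:=\check\psi$. Then $g$ is a Schwartz function with no zeros on $[0,1]$. By \eqref{eq:Sa},
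\[
S_\Aa(g|_\Z)(x)=M^{-n/2}e(x\xi_\Aa/M^n)\,g(x/M^n).
\]
Restrict $Y_{n,n}$ to the inputs for which each $f_\Aa$ is a multiple of $w_0g|_\Z$, and keep only the rows $x\in\CC_n$. In orthonormal bases, the resulting square matrix is
\[
\|w_0g\|_{\ell^2}^{-1}\,\diag\big(w_n(x)g(x/M^n)\big)_{x\in\CC_n}\,F_n.
\]
For $x\in\CC_n$ we have $d_n(x)\le1$ and $x/M^n\in[0,1]$. So the diagonal entries are bounded below in modulus, uniformly in $n$. By Lemma~\ref{lem:FFT},
\begin{equation}\label{eq:minor}
\Phi(M^{\nu n}Y_{n,n})\ge|\A|^n\big(n(\nu-\nu_0)-C\big)\qquad\text{for all }n\ge1.
\end{equation}

Now fix $n\ge n_0$, and apply \eqref{eq:minor} with $jn$ in place of $n$. By \eqref{eq:compose} and Lemma~\ref{lem:Phi}(i),
\[
jn(\nu-\nu_0)-C\le|\A|^{-jn}\,\Phi(M^{\nu jn}Y_{jn,jn})\le\sum_{i=1}^j|\A|^{-in}\,\Phi(M^{\nu n}Y_{n,in}).
\]
The terms with $i=1,2$ are finite by Lemma~\ref{lem:blocks}(i). Each of the others is $\varphi_n(\nu)+O(1)$ by \eqref{eq:compare}. Divide by $j$ and let $j\to\infty$. This gives $\varphi_n(\nu)\ge n(\nu-\nu_0)-C$, and hence $u_P(\nu)\ge\nu-\nu_0$.
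\end{proof}

\subsection{From singular values to eigenvalues}
We finish with the proof of Proposition~\ref{prop:linalg}.

\begin{proof}
Put $\rho:=M^{\epsilon n}$, and let $R=U\Sigma V^*$ be a singular value decomposition. Split the singular values into three groups: those above $\rho$, those in $[\rho^{-1},\rho]$, and those below $\rho^{-1}$. Write accordingly
\[
R=R_++R_0+R_-,\qquad R_+=U_+\Sigma_+V_+^*,
\]
and let $d$ be the rank of $R_+$. Then $R_0$ has rank $m$, and $d+m\le D$.

The $d\times d$ matrix $H:=V_+^*U_+$ measures the angles between the directions that $R$ produces by expansion and those that it expands next. Let $m'$ be the number of singular values of $H$ below $\rho^{-1/2}$.

\emph{Step 1: transversality.} We claim that
\begin{equation}\label{eq:mprime}
m'\le5m+\frac{2(\Delta+D)}{\epsilon n}.
\end{equation}
Factor $\Sigma=\Sigma_1\Sigma_2$, where $\Sigma_1:=\max(\Sigma/\rho,1)$ and $\Sigma_2:=\min(\Sigma,\rho)$. Then
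\[
R^2=U\Sigma_1T\Sigma_1V^*,\qquad T:=\Sigma_2V^*U\Sigma_2,
\]
and $\Phi(\Sigma_1)\le\Phi(R)-\epsilon nd$.

We have $\|T\|\le\rho^2$. Since $s_j(T)\le\rho\,s_j(\Sigma_2)$, at most $d+m$ singular values of $T$ exceed $1$. Splitting both factors $\Sigma_2$ into the three groups, we can write $T$ as the sum of three matrices: $\rho^2(H\oplus0)$, a matrix of rank at most $2m$, and a matrix of norm at most $3$. Hence at most $d-m'+2m$ singular values of $T$ exceed $4\rho^{3/2}$. As $\log4\le1$, it follows that
\[
\Phi(T)\le(d+m)\big(\tfrac32\epsilon n+1\big)+\tfrac12\epsilon n\,(d-m'+2m).
\]
By Lemma~\ref{lem:Phi}(i),
\[
\Phi(R^2)\le2\Phi(\Sigma_1)+\Phi(T)\le2\Phi(R)+\tfrac12\epsilon n\,(5m-m')+D,
\]
which is \eqref{eq:mprime}.

\emph{Step 2: a modification of small rank.} Raise the $m'$ small singular values of $H$ to $\rho^{-1/2}$. This gives a matrix $H'$ of rank $m'$ and norm at most $1$ such that all singular values of $H+H'$ are at least $\rho^{-1/2}$. Put
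\[
U':=U_++V_+H',\qquad R':=U'\Sigma_+V_+^*+R_-.
\]
Then $R'-R$ has rank at most $m+m'$ and norm at most $2\|R\|$. By the identity $\det(1-AB)=\det(1-BA)$,
\[
\det(1-R')=\det(1-R_-)\,\det\Sigma_+\,\det\big(\Sigma_+^{-1}-V_+^*(1-R_-)^{-1}U'\big).
\]
We have $\|R_-\|\le\rho^{-1}$, and the trace norm of $R_-$ is at most $D+1$. So $\log|\det(1-R_-)|\ge-CD$. Next, $\log\det\Sigma_+\ge\Phi(R)-\epsilon nm$. Finally, the matrix in the last determinant differs from $-(H+H')$ by at most $4/\rho$ in norm, so its singular values are at least $\frac12\rho^{-1/2}$. Altogether,
\begin{equation}\label{eq:Rprime}
\log|\det(1-R')|\ge\Phi(R)-C(\epsilon n+1)D.
\end{equation}

\emph{Step 3: removing the modification.} We have
\[
\det(1-R')=\det(1-R)\,\det\big(1-(1-R)^{-1}(R'-R)\big).
\]
The matrix $(1-R)^{-1}(R'-R)$ has rank at most $m+m'$ and norm at most $2M^{2Ln}$. So the last factor has modulus at most $M^{3Ln(m+m')}$. Combining this with \eqref{eq:mprime} and \eqref{eq:Rprime} completes the proof.
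\end{proof}

\end{document}
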